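\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}

\title{Proper affine deformations form convex cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the proper affine deformations of any Zariski dense subgroup of $\SO(p+1,p)$ form two opposite convex cones. No Anosov, relative Anosov or finite generation hypothesis is needed. This follows from a necessary and sufficient condition for properness in terms of Margulis invariants, which also holds for the adjoint representations of all split or complex semisimple groups.
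\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a group acting linearly on a finite-dimensional real vector space $V$ through a representation $\rho$. An \emph{affine deformation} of $\rho$ is a cocycle $u:\Gamma\to V$, that is, a map such that
$$\gamma\cdot x:=\rho(\gamma)x+u(\gamma)$$
defines an action. We call $u$ \emph{proper} if this action is properly discontinuous. This depends only on the class of $u$ in $H^1(\Gamma,V)$. When $\Gamma$ is torsion-free, the quotient is then a complete affine manifold. The first nonsolvable examples, with $V=\R^{2,1}$, are due to Margulis \cite{margulis}.

Properness is not visibly a convex condition on $u$. Nevertheless, Goldman, Labourie and Margulis proved the following.

\begin{proposition}[\cite{glm}]\label{prop:glm}
Let $\Gamma$ be a nonelementary convex cocompact Fuchsian group acting irreducibly on $\R^{2p+1}$. The proper classes in $H^1(\Gamma,\R^{2p+1})$ form two opposite open convex cones, possibly empty.
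\end{proposition}

For $p=1$, Danciger, Gu\'eritaud and Kassel \cite{dgk} parametrized these cones by strip deformations, and Gu\'eritaud \cite{gueritaud} showed that for the simplest surfaces the parametrization can be chosen to trace out a convex hypersurface. The purpose of this paper is to show that the convexity of the cones owes nothing to surfaces or to hyperbolicity. It holds for every Zariski dense linear part.

\subsection{The Margulis invariant}\label{sec:radial}
Throughout, $L$ is the group of real points of a connected semisimple linear algebraic group over $\R$, and is not compact. Let $A$ be the identity component of a maximal split torus and $Z$ its centralizer. Let $V$ be an algebraic representation of $L$, and $V^0$ the subspace fixed by $A$. We call $V$ \emph{radial} if
\begin{itemize}
\item every weight of $A$ on $V$ is an integer multiple of a restricted root;
\item $Z$ fixes $V^0$ pointwise.
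\end{itemize}
The following are radial, and so are direct sums of radial representations:
\begin{itemize}
\item the standard representation $\R^{p+1,p}$ of $\SO(p+1,p)$, the $7$-dimensional representation of the split group $G_2$, and the irreducible representations of $\SL_2(\R)$ of odd dimension. In these cases $\dim V^0=1$;
\item the adjoint representation of any split or complex semisimple group.
\end{itemize}

Let $\rho:\Gamma\to L$ have Zariski dense image and let $u:\Gamma\to V$ be a cocycle. If $\rho(\gamma)$ is loxodromic, we also call $\gamma$ loxodromic. Such an element acts by a translation on a canonical affine subspace modelled on $V^0$. The translation vector is the \emph{Margulis invariant} $\alpha_u(\gamma)\in V^0$; see Section~\ref{sec:invariant}. It is linear in $u$.

\subsection{Convex cones}
Suppose that $\dim V^0=1$, and identify $V^0$ with $\R$. Define
$$\mathcal N:=\{[u]\in H^1(\Gamma,V)\mid \alpha_u(\gamma)\geq 0 \text{ for all loxodromic }\gamma\}.$$
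This is a convex cone by definition. Let $\mathcal P\subset\mathcal N$ be the set of its proper classes.

\begin{theorem}\label{thm:convex}
Let $\Gamma$ be any group and $\rho:\Gamma\to\SO(p+1,p)$ any representation with Zariski dense image, and let $V=\R^{p+1,p}$. More generally, let $V$ be a radial representation of $L$ with $\dim V^0=1$, and let $\rho:\Gamma\to L$ have Zariski dense image.
\begin{enumerate}
\item The set of proper classes is the disjoint union of $\mathcal P$ and $-\mathcal P$.
\item We have $\mathcal P+\mathcal N\subset\mathcal P$. In particular, $\mathcal P$ is a convex cone.
\item If $\Gamma$ is finitely generated and $\mathcal P\neq\emptyset$, then $\mathcal P$ contains the relative interior of $\mathcal N$.
\end{enumerate}
\end{theorem}

Assertion (1) is the opposite sign lemma of Margulis \cite{margulis}, extended to $\SO(p+1,p)$ by Abels, Margulis and Soifer \cite{ams2}. The new content is in (2) and (3). By (3), as soon as a finitely generated linear group has one proper deformation, the sign lemma is the only obstruction to properness, except on the relative boundary of $\pm\mathcal N$.

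\subsection{A properness criterion}
Fix a Euclidean norm on $V$, and define the \emph{excursion} of $\gamma\in\Gamma$ by
$$\tau_u(\gamma):=\min_{x\in V}\big(|x|+|\gamma\cdot x|\big).$$
The cocycle $u$ is proper if and only if $\tau_u$ tends to infinity, in the sense that $\{\gamma\mid\tau_u(\gamma)\leq R\}$ is finite for all $R$. Our main estimate says that the excursion of an element can be read off from the Margulis invariants of finitely many of its neighbours.

\begin{theorem}\label{thm:criterion}
Let $V$ be a radial representation of $L$, let $\rho:\Gamma\to L$ have Zariski dense image, and let $\varepsilon>0$. There exist $h_1,\dots,h_r\in\Gamma$ and $C\geq1$ with the following property. For every cocycle $u:\Gamma\to V$ and every $\gamma\in\Gamma$, there are at least $(1-\varepsilon)r$ indices $i$ such that $\gamma h_i$ is loxodromic and
\begin{equation}\label{eq:main}
C^{-1}\tau_u(\gamma)-C\Vert u\Vert\;\leq\;|\alpha_u(\gamma h_i)|\;\leq\;C\tau_u(\gamma)+C\Vert u\Vert,
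\end{equation}
where $\Vert u\Vert:=\max_j|u(h_j)|$.

In particular, if $\varepsilon<\frac12$, then $u$ is proper if and only if the median of $|\alpha_u(\gamma h_1)|,\dots,|\alpha_u(\gamma h_r)|$ tends to infinity with $\gamma$, undefined terms being counted as $0$.
\end{theorem}

We record two consequences. In the first, we say that $u$ has \emph{type} $\mathcal C$ if all its Margulis invariants lie in the set $\mathcal C\subset V^0$.

\begin{corollary}\label{cor:sum}
In the setting of Theorem~\ref{thm:criterion}, let $\mathcal C\subset V^0$ be a closed convex cone containing no line, and let $u_1,\dots,u_k$ have type $\mathcal C$. Then $u_1+\dots+u_k$ is proper if and only if the diagonal action on $V^k$ given by $(u_1,\dots,u_k)$ is properly discontinuous. In particular, the proper cocycles of type $\mathcal C$ form a convex cone.
\end{corollary}

In the second, both the Lie group and the dimension are allowed to change.

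\begin{corollary}\label{cor:dominate}
Let $\rho:\Gamma\to L$ and $\rho':\Gamma\to L'$ have Zariski dense images. Let $u$ and $u'$ be cocycles with values in radial representations of $L$ and $L'$ respectively. Suppose that $|\alpha_{u'}(\gamma)|\geq|\alpha_u(\gamma)|$ whenever $\rho(\gamma)$ and $\rho'(\gamma)$ are both loxodromic. If $u$ is proper, then so is $u'$.
\end{corollary}

The proof of Proposition~\ref{prop:glm} integrates the Margulis invariant against the invariant measures of a flow on a compact space. This method was extended to Anosov linear parts by Ghosh and Treib \cite{gt} for $\SO(p+1,p)$, and by Ghosh \cite{ghosh} for split semisimple groups. Parabolic elements in dimension $3$ are treated by Charette and Drumm \cite{cd}, by Choi, Drumm and Goldman \cite{cdg}, and by Choi \cite{choi}. See \cite{ddgs} for a survey.

For a general Zariski dense group there is no such compact flow space. The group may also contain unbounded sequences which stay near a wall of the Weyl chamber, and which therefore have no attracting flag in the limit. We compactify the Cartan decomposition instead. Multiplying by a finite set to make elements loxodromic is an idea of Abels, Margulis and Soifer \cite{ams1}, also used by Benoist \cite{benoist}. It leads readily to the upper bound in \eqref{eq:main}. The point here is the lower bound, on which convexity rests: no part of the excursion is hidden from the Margulis invariants of the neighbours.

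These results have clear limits. They do not decide when $\mathcal P$ is nonempty, they do not assert that it is open, and they require $V$ to be radial. They also say nothing about the conjecture of \cite{dgk} on the shape of the strip map, which is the subject of \cite{gueritaud}.

\subsection{Plan}
Section~\ref{sec:background} recalls flags, loxodromic elements and the Margulis invariant. Theorem~\ref{thm:criterion} is proved in Section~\ref{sec:criterion}. The corollaries and Theorem~\ref{thm:convex} are deduced in Section~\ref{sec:convex}. Section~\ref{sec:illustration} gives examples.

\section{Background}\label{sec:background}

\subsection{Weights and flags}
Choose positive restricted roots, and let $\Pi$ be the set of simple ones. Let $N$ and $N^-$ be the unipotent groups generated by the positive and by the negative root spaces, and let $B:=ZN$. Let $A^+\subset A$ be the closed positive chamber and $K$ a maximal compact subgroup with $L=KA^+K$. Changing the norm on $V$ only affects constants, so we may assume that it is $K$-invariant and that the weight spaces are orthogonal.

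Since $V$ is radial, we have
$$V=V^+\oplus V^0\oplus V^-,$$
where $V^+$ (resp.\ $V^-$) is the sum of the weight spaces of the positive multiples of positive (resp.\ negative) roots. We write $v=v^++v^0+v^-$ and $\pi_0(v):=v^0$. Every $a\in A^+$ is $1$-Lipschitz on $V^-$, and $a^{-1}$ is $1$-Lipschitz on $V^+$. The group $B$ preserves $V^+$ and $V^+\oplus V^0$, and acts trivially on their quotient. The symmetric statement holds for $ZN^-$.

\begin{lemma}\label{lem:sl2}
If $v\in V^0\oplus V^-$ satisfies $\pi_0(nv)=0$ for all $n\in N$, then $v=0$. The same holds for $v\in V^0\oplus V^+$, with $N^-$ in place of $N$.
\end{lemma}

\begin{proof}
Replacing $n$ by $a^{-1}na$ shows that $av$ satisfies the hypothesis for every $a\in A$. Hence so does each weight component of $v$, and we may assume that $v$ has weight $-j\beta$, with $\beta$ a positive root and $j\geq0$. A nonzero vector $Y$ in the root space of $\beta$ belongs to an $\mathfrak{sl}_2$-triple whose semisimple element is the coroot of $\beta$. This element acts on $v$ by $-2j$. By the representation theory of $\mathfrak{sl}_2$, the vector $\pi_0(e^Yv)=Y^jv/j!$ vanishes only if $v=0$. The second statement is symmetric.
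\end{proof}

Let $\F:=L/B$ be the flag variety, endowed with a Riemannian metric. Let $\xi_0$ and $\eta_0$ be the flags with stabilizers $B$ and $ZN^-$. A pair of flags is \emph{transverse} if it has the form $(\xi,\eta)=c(\xi_0,\eta_0)$ with $c\in L$. The flags transverse to $\eta_0$ form the cell $N^-\xi_0$, and those transverse to $\xi_0$ form the cell $N\eta_0$. These cells are Zariski open, and are isomorphic to $N^-$ and $N$ as algebraic varieties.

For a transverse pair $(\xi,\eta)=c(\xi_0,\eta_0)$, put
$$\pi_{\xi,\eta}:=\pi_0\circ c^{-1}:V\longrightarrow V^0.$$
The element $c$ is unique up to $Z$, so $\pi_{\xi,\eta}$ is well defined. It is a regular function of the transverse pair, and for $g\in L$ we have
\begin{equation}\label{eq:equiv}
\pi_{g\xi,g\eta}\circ g=\pi_{\xi,\eta}.
\end{equation}

\subsection{Loxodromic elements}\label{sec:invariant}
Write $Z=MA$ with $M$ compact. An element $g\in L$ is \emph{loxodromic} if $g=c\,ma\,c^{-1}$, with $m\in M$ and $a$ in the interior of $A^+$. Its attracting and repelling flags are $g^+:=c\xi_0$ and $g^-:=c\eta_0$. We write $V^+(g):=cV^+$, and define $V^0(g)$ and $V^-(g)$ likewise.

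\begin{fact}\label{fact:lox}
The following are standard (see \cite{benoist,prasad}).
\begin{enumerate}
\item Every Zariski dense subgroup of $L$ contains a loxodromic element.
\item If $g$ is loxodromic, then as $m\to+\infty$ the maps $g^m$ converge to the constant map $g^+$ in the $C^1$ topology, uniformly on compact sets of flags transverse to $g^-$.
\item If $g\in L$ fixes a flag $\xi$ and its derivative at $\xi$ has norm less than $1$, then $g$ is loxodromic and $g^+=\xi$.
\end{enumerate}
\end{fact}

If $g=\rho(\gamma)$ is loxodromic, the Margulis invariant of $\gamma$ is
$$\alpha_u(\gamma):=\pi_{g^+,g^-}(u(\gamma)).$$
By \eqref{eq:equiv}, it depends only on the class of $u$ and on the conjugacy class of $\gamma$. Since $g-1$ is invertible on $V^+(g)\oplus V^-(g)$, the element $\gamma$ preserves an affine subspace parallel to $V^0(g)$, called its \emph{axis}. It acts there as the translation by $c\,\alpha_u(\gamma)$.

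\section{Proof of Theorem \ref{thm:criterion}}\label{sec:criterion}

\subsection{Coordinates for the excursion}
Let $\gamma\in\Gamma$, and write $g:=\rho(\gamma)=kak'$ with $k,k'\in K$ and $a\in A^+$. There is a unique vector $w\in V$ such that
\begin{equation}\label{eq:w}
k^{-1}u(\gamma)=w^-+w^0-a\,w^+.
\end{equation}

\begin{lemma}\label{lem:w}
We have $\frac12|w|\leq\tau_u(\gamma)\leq2|w|$.
\end{lemma}

\begin{proof}
The element $\gamma$ takes $k'^{-1}w^+$ to $k(w^-+w^0)$, which gives the upper bound. Conversely, let $x\in V$, and put $b:=k'x$ and $b':=k^{-1}(\gamma\cdot x)$. Then $k^{-1}u(\gamma)=b'-ab$. Hence $w^-+w^0$ is the component of $b'-ab$ in $V^-\oplus V^0$, and $w^+$ is the component of $b-a^{-1}b'$ in $V^+$. Each has norm at most $|b|+|b'|=|x|+|\gamma\cdot x|$.
\end{proof}

\subsection{Compactifying the Cartan decomposition}
For $t=(t_\sigma)\in\R^\Pi$ and a positive root $\beta=\sum_{\sigma\in\Pi}m_\sigma\sigma$, put $t^\beta:=\prod t_\sigma^{m_\sigma}$. For $n\in N$, let $n_t\in N$ be obtained by multiplying the component of $\log n$ in each root space $\beta$ by $t^\beta$. For $\bar n\in N^-$, define $\bar n_t$ in the same way, multiplying the component in the root space $-\beta$ by $t^\beta$. These operations are polynomial in all variables. If $a\in A^+$ and $t_\sigma=e^{-\sigma(\log a)}$, then $t\in(0,1]^\Pi$ and
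\begin{equation}\label{eq:conj}
\bar n_t=a\bar na^{-1},\qquad n_t=a^{-1}na.
\end{equation}

Consider the compact space
$$X:=K\times[0,1]^\Pi\times K\times\{v\in V\mid |v|=1\}.$$
We say that a pair of flags $(\xi,\eta)$ is \emph{admissible} for $x=(k,t,k',v)\in X$ if
\begin{enumerate}[(i)]
\item $k'\xi=\bar n\xi_0$ and $k^{-1}\eta=n\eta_0$ for some $\bar n\in N^-$ and $n\in N$;
\item the pairs $(\bar n_t\xi_0,n\eta_0)$ and $(\bar n\xi_0,n_t\eta_0)$ are both transverse.
\end{enumerate}
In that case we define linear maps $P,Q:V\to V^0$ and a vector $\Psi\in V^0$ by
$$P:=\pi_{\bar n_t\xi_0,\,n\eta_0},\qquad Q:=\pi_{\bar n\xi_0,\,n_t\eta_0},\qquad
\Psi(x,\xi,\eta):=P(v^-+v^0)-Q(v^+).$$
Let $\mathcal U$ be the set of admissible triples $(x,\xi,\eta)$ at which $\Psi\neq0$. It is open in $X\times\F\times\F$.

To a cocycle $u$ and an element $\gamma$ we associate the point $x=(k,t,k',v)\in X$, where $\rho(\gamma)=g=kak'$, where $t$ is as in \eqref{eq:conj}, and where $v=w/|w|$ for the vector $w$ of \eqref{eq:w}. If $w=0$, we take $v$ arbitrary. For an admissible pair $(\xi,\eta)$, equation \eqref{eq:conj} gives
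\begin{equation}\label{eq:action}
g\xi=k\bar n_t\xi_0,\qquad g^{-1}\eta=k'^{-1}n_t\eta_0.
\end{equation}
Therefore, by \eqref{eq:equiv}, we have $\pi_{g\xi,\eta}=Pk^{-1}$ and $Pa=Q$. Together with \eqref{eq:w}, this yields
\begin{equation}\label{eq:identity}
\pi_{g\xi,\eta}\big(u(\gamma)+gb\big)=|w|\,\Psi(x,\xi,\eta)+Q(k'b)\qquad\text{for all } b\in V.
\end{equation}

The next lemma is the key point. It holds on all of $X$, including the faces where some coordinates of $t$ vanish and others do not.

\begin{lemma}\label{lem:key}
For every $x\in X$ there is a pair $(\xi,\eta)$ with $(x,\xi,\eta)\in\mathcal U$.
\end{lemma}

\begin{proof}
Suppose that $\Psi$ vanishes on all pairs admissible for $x=(k,t,k',v)$.

Take first $\bar n=1$, and $n\in N$ arbitrary. The corresponding pair is admissible, with $P=\pi_0n^{-1}$ and $Q=\pi_0n_t^{-1}$. Since $N$ preserves $V^+$, we have $Q(v^+)=0$. Thus $\pi_0n^{-1}(v^-+v^0)=0$ for all $n\in N$, and Lemma~\ref{lem:sl2} gives $v^-+v^0=0$.

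Now take $n=1$, and $\bar n\in N^-$ arbitrary. The pair is again admissible, with $Q=\pi_0\bar n^{-1}$. Thus $\pi_0\bar n^{-1}v^+=0$ for all $\bar n\in N^-$, and Lemma~\ref{lem:sl2} gives $v^+=0$. This contradicts $|v|=1$.
\end{proof}

\subsection{Finitely many test flags}
Fix $f\in\Gamma$ with $\rho(f)$ loxodromic, and write $f^\pm$ for its flags.

\begin{lemma}\label{lem:finite}
There exist $r\geq1$ and $y_i,z_i\in\Gamma$, for $1\leq i\leq r$, such that the flags $\xi_i:=\rho(y_i)f^+$ and $\eta_i:=\rho(z_i)^{-1}f^-$ have the following property. For every $x\in X$, we have $(x,\xi_i,\eta_i)\in\mathcal U$ for at least $(1-\varepsilon)r$ indices $i$.
\end{lemma}

\begin{proof}
Conditions (i) and (ii) and the formula for $\Psi$ make sense for all $x$ in $L\times\R^\Pi\times L\times V$. Apply them to $(\xi,\eta)=(yf^+,z^{-1}f^-)$, with $y,z\in L$. Condition (i) is Zariski open in $(x,y,z)$, and where it holds, $n$ and $\bar n$ are regular functions. Condition (ii) is therefore Zariski open too, and where it holds, $\Psi$ is regular. So the admissible triples with $\Psi\neq0$ form a Zariski open subset of a real affine variety. Taking a sum of squares, we can write this subset as $\{D\neq0\}$ for a single polynomial $D(x,y,z)$.

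The functions $D(x,\cdot,\cdot)$ all lie in one finite-dimensional space $\mathcal E$ of polynomial functions on $L\times L$. Let $e:=\dim\mathcal E$. By Lemma~\ref{lem:key}, none of these functions vanishes identically when $x\in X$.

Choose an integer $r\geq e/\varepsilon$. We pick the pairs $(y_i,z_i)$ inductively. For each set $I$ of at most $e-1$ earlier indices, choose a nonzero $D_I\in\mathcal E$ which vanishes at $(\rho(y_j),\rho(z_j))$ for all $j\in I$. The variety $L\times L$ is irreducible and $\rho(\Gamma)\times\rho(\Gamma)$ is Zariski dense in it. We can therefore choose the next pair so that none of the $D_I$ vanishes at its image.

By construction, any $e$ of the $r$ evaluation maps are linearly independent on $\mathcal E$. Hence a nonzero element of $\mathcal E$ vanishes at fewer than $e\leq\varepsilon r$ of the chosen points.
\end{proof}

We now make this uniform. Since $\mathcal U$ is open, each $x\in X$ has a compact neighbourhood $X(x)$ such that, for at least $(1-\varepsilon)r$ indices $i$, the product of $X(x)$ with small closed balls around $\xi_i$ and $\eta_i$ lies in $\mathcal U$. Finitely many of these neighbourhoods cover $X$. We obtain compact sets $X_1,\dots,X_r\subset X$, and closed convex balls $\Delta_i,\Delta_i'\subset\F$ of positive radius centred at $\xi_i,\eta_i$, such that
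\begin{itemize}
\item every $x\in X$ belongs to at least $(1-\varepsilon)r$ of the sets $X_i$;
\item $X_i\times\Delta_i\times\Delta_i'\subset\mathcal U$ for all $i$.
\end{itemize}
By compactness, there is $C_0\geq1$ such that on each of these products,
\begin{equation}\label{eq:bounds}
C_0^{-1}\leq|\Psi|\leq C_0,\qquad \Vert Q\Vert\leq C_0.
\end{equation}

\subsection{Closing up}
Put $h_i:=y_if^mz_i$, where $m$ is a large integer.

\begin{lemma}\label{lem:close}
For $m$ large enough, independently of $u$ and $\gamma$, the following holds. If the point $x$ associated to $(u,\gamma)$ lies in $X_i$, then $\rho(\gamma h_i)$ is loxodromic. Its attracting and repelling flags are $\rho(\gamma)\xi$ and $\eta$, for some $\xi\in\Delta_i$ and $\eta\in\Delta_i'$.
\end{lemma}

\begin{proof}
Let $g=\rho(\gamma)$. By \eqref{eq:action}, the restriction of $g$ to $\Delta_i$ is the map $\xi\mapsto k\bar n_t\xi_0$. This expression is smooth in $(k,t,k',\xi)$ wherever (i) holds. Since $X_i\times\Delta_i$ is compact, the derivative of $g$ on $\Delta_i$ is bounded independently of $x\in X_i$. By (ii) and compactness, $g(\Delta_i)$ lies in a compact set of flags transverse to $\eta_i$, also independent of $x\in X_i$.

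By Fact~\ref{fact:lox}(2), on this compact set $\rho(h_i)$ converges in the $C^1$ topology to the constant map $\xi_i$ as $m\to+\infty$. So for $m$ large, $\rho(h_i)g$ maps $\Delta_i$ into itself with derivative of norm at most $\frac12$. It has a fixed point $\xi\in\Delta_i$, and by Fact~\ref{fact:lox}(3) it is loxodromic with attracting flag $\xi$. Its conjugate $g\rho(h_i)$ is then loxodromic with attracting flag $g\xi$.

Symmetrically, \eqref{eq:action} and (ii) show that $g^{-1}$ maps $\Delta_i'$, with bounded derivative, into a fixed compact set of flags transverse to $\xi_i$. On that set $\rho(h_i)^{-1}$ converges to the constant map $\eta_i$. So for $m$ large, the attracting flag $\eta$ of $\rho(h_i)^{-1}g^{-1}$ lies in $\Delta_i'$. This is the repelling flag of $g\rho(h_i)$.
\end{proof}

Fix such an $m$. Given $u$ and $\gamma$, let $i$ be one of the at least $(1-\varepsilon)r$ indices with $x\in X_i$, and let $\xi,\eta$ be as in Lemma~\ref{lem:close}. The cocycle relation and \eqref{eq:identity} give
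$$\alpha_u(\gamma h_i)=\pi_{g\xi,\eta}\big(u(\gamma)+g\,u(h_i)\big)=|w|\,\Psi(x,\xi,\eta)+Q\big(k'u(h_i)\big).$$
By \eqref{eq:bounds} and Lemma~\ref{lem:w}, inequality \eqref{eq:main} holds with $C=2C_0$.

If $\varepsilon<\frac12$, more than half of the numbers $|\alpha_u(\gamma h_i)|$ satisfy \eqref{eq:main}, and hence so does their median. This proves Theorem~\ref{thm:criterion}.\qed

\section{Proof of Theorem \ref{thm:convex}}\label{sec:convex}

\subsection{Adding cocycles}
We first prove Corollary~\ref{cor:sum}. Put $u:=u_1+\dots+u_k$. The diagonal action on $V^k$ is properly discontinuous if and only if $\sum_j\tau_{u_j}$ tends to infinity. So it is enough to find $c,c'>0$ such that, for all $\gamma\in\Gamma$,
\begin{equation}\label{eq:sum}
c\sum_j\tau_{u_j}(\gamma)-c'\;\leq\;\tau_u(\gamma)\;\leq\;\sum_j\tau_{u_j}(\gamma).
\end{equation}
The upper bound holds for arbitrary cocycles: add up points realizing the minima $\tau_{u_j}(\gamma)$.

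For the lower bound, apply Theorem~\ref{thm:criterion} with $\varepsilon<1/(k+1)$. For each $\gamma$ there is then an index $i$ for which \eqref{eq:main} holds simultaneously for $u_1,\dots,u_k$ and $u$. Since $\mathcal C$ is closed, convex and contains no line, there is $c_0>0$ such that $|\sum v_j|\geq c_0\sum|v_j|$ for all $v_j\in\mathcal C$. Therefore
\begin{align*}
C\tau_u(\gamma)+C\Vert u\Vert\;\geq\;|\alpha_u(\gamma h_i)|
&\;\geq\;c_0\sum_j|\alpha_{u_j}(\gamma h_i)|\\
&\;\geq\;c_0\sum_j\big(C^{-1}\tau_{u_j}(\gamma)-C\Vert u_j\Vert\big).
\end{align*}
This proves \eqref{eq:sum} and Corollary~\ref{cor:sum}.\qed

\subsection{Changing the linear part}
We now prove Corollary~\ref{cor:dominate}. Let $V$ and $V'$ be the two representations. Passing to a subgroup of finite index does not affect properness. We may therefore assume that the Zariski closure $L''$ of $(\rho,\rho')(\Gamma)$ in $L\times L'$ is Zariski connected.

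As an algebraic group, $L''$ surjects onto both factors. Its radical has trivial image in each, so it is semisimple. Choose a maximal split torus and positive roots of $L''$ compatibly with those of $L$ and $L'$. Then $V\oplus V'$ is a radial representation of $L''$, and a loxodromic element of $L''$ is loxodromic in both factors. The Margulis invariants of the cocycles $(u,0)$ and $(0,u')$ at such an element are those of $u$ and $u'$.

Apply Theorem~\ref{thm:criterion} to $L''$ with $\varepsilon<\frac12$. For each $\gamma$, some index satisfies \eqref{eq:main} for both cocycles. The hypothesis then gives $\tau_{u'}\geq c\,\tau_u-c'$ on $\Gamma$, for some constants $c,c'>0$.\qed

\subsection{The sign lemma}
From now on $V^0=\R$. For completeness we include the crossing argument of Margulis \cite{margulis}, in the present generality.

\begin{lemma}\label{lem:sign}
If $u$ is proper, then its Margulis invariants are either all positive or all negative.
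\end{lemma}

\begin{proof}
A loxodromic element has infinite order, and it fixes its axis pointwise if its invariant vanishes. So no invariant vanishes.

Suppose that $\gamma_1,\gamma_2$ are loxodromic, with linear parts $g_1,g_2$ and invariants $\alpha_1>0>\alpha_2$. By Zariski density we may conjugate $\gamma_2$ so that $g_2^+$ is transverse to $g_1^-$ and different from $g_1^+$. Let $o_j$ be a point on the axis of $\gamma_j$, and let $e_j\in V^0(g_j)$ satisfy $\pi_{g_j^+,g_j^-}(e_j)=1$.

By transversality, the affine subspaces
$$o_1+V^0(g_1)+V^-(g_1)\qquad\text{and}\qquad o_2+V^0(g_2)+V^+(g_2)$$
meet in a line. Parametrize it as $x(s)=x(0)+se$, with $\pi_{g_2^+,g_1^-}(e)=1$. Since $B$ acts trivially on $(V^+\oplus V^0)/V^+$, and symmetrically for $ZN^-$, we have $e\in e_2+V^+(g_2)$ and $e\in e_1+V^-(g_1)$. Hence there is $\theta<1$ such that, for all integers $l,m\geq0$,
\begin{align*}
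\gamma_1^{\,l}\cdot x(s)&=(s+l\alpha_1)\,e_1+O\big(1+\theta^l|s|\big),\\
\gamma_2^{-m}\cdot x(s)&=(s-m\alpha_2)\,e_2+O\big(1+\theta^m|s|\big).
\end{align*}
Take $s=m\alpha_2$ and $l=\lfloor -m\alpha_2/\alpha_1\rfloor$. Both points stay bounded as $m\to+\infty$, so the elements $\gamma_1^{\,l}\gamma_2^{\,m}$ have bounded excursion.

These elements are pairwise distinct. Otherwise a nontrivial power of $g_2$ would be a power of $g_1$, forcing $g_2^+\in\{g_1^+,g_1^-\}$. This contradicts properness.
\end{proof}

\subsection{Conclusion}
The cocycles $u$ and $-u$ define conjugate actions and have opposite invariants. Assertion (1) of Theorem~\ref{thm:convex} therefore follows from Lemma~\ref{lem:sign} and Fact~\ref{fact:lox}(1).

For (2), let $[u]\in\mathcal P$ and $[u']\in\mathcal N$. The diagonal action on $V^2$ is properly discontinuous, because its first factor is. Corollary~\ref{cor:sum}, with $\mathcal C=[0,+\infty)$, shows that $u+u'$ is proper. As $\mathcal P$ is also invariant under positive scaling, it is a convex cone.

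For (3), the space $H^1(\Gamma,V)$ is finite-dimensional. Let $[u_0]\in\mathcal P$, and let $[u]$ lie in the relative interior of $\mathcal N$. For small $\delta>0$ we have $[u-\delta u_0]\in\mathcal N$. Hence
$$[u]=[\delta u_0]+[u-\delta u_0]\in\mathcal P+\mathcal N\subset\mathcal P.$$
This proves Theorem~\ref{thm:convex}.\qed

\section{Illustration}\label{sec:illustration}

Let $\Gamma$ be the fundamental group of a convex cocompact hyperbolic surface with nonempty boundary, and let $V=\R^{2,1}$. Cocycles are infinitesimal deformations of the surface, and $\alpha_u(\gamma)$ is, up to normalization, the derivative of the length of $\gamma$. The cone $\mathcal P$ consists of the strip deformations along systems of arcs which cut the surface into disks \cite{dgk}. A strip along a single arc leaves some closed geodesic unchanged, so it lies in $\mathcal N\smallsetminus\mathcal P$. Thus the boundary of $\mathcal N$ cannot be included in Theorem~\ref{thm:convex}(3). Corollary~\ref{cor:sum} is the general form of the fact that several such deformations, none of them proper, can add up to a proper one.

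The neighbours $\gamma h_i$ in Theorem~\ref{thm:criterion} cannot be replaced by $\gamma$ itself. In any proper action covered by the theorem, the infinitely many conjugates of a loxodromic element share one Margulis invariant, while their excursions tend to infinity.

Finally, some hypothesis on the weights is needed. Let $\Gamma\subset\SL_2(\R)$ be the free group generated by
$$\gamma=\begin{pmatrix}1&2\\0&1\end{pmatrix}$$
and its transpose, acting on $V=\R^2$, and choose a cocycle with $u(\gamma)=(0,1)$. The element $\gamma^m$ adds $m$ to the second coordinate, so $\tau_u(\gamma^m)\geq m$. But $V^0=0$, so every Margulis invariant vanishes and the lower bound in \eqref{eq:main} fails. We do not know whether the conclusion of Theorem~\ref{thm:convex} has an analogue for irreducible representations which have a zero weight but are not radial.

\end{document}
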